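\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\bN{\mathbb N}
\def\bR{\mathbb R}
\def\cE{\mathcal E}
\def\cH{\mathcal H}
\def\cJ{\mathcal J}
\def\cL{\mathcal L}
\def\cS{\mathcal S}
\def\fg{\mathfrak g}
\def\Gh{\widehat G}
\def\wh{\widehat}
\def\eps{\varepsilon}
\def\tr{\operatorname{Tr}}
\def\ind{\operatorname{ind}}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title[Hypoellipticity without homogeneity]
{Hypoellipticity without homogeneity\\ on nilpotent Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 35H10; Secondary 22E30, 35S05, 43A80}
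\keywords{Hypoelliptic operators, nilpotent Lie groups, difference operators}

\begin{abstract}
We characterise by their symbols all the hypoelliptic left-invariant scalar
differential operators on the Heisenberg group, and on any nilpotent Lie group
of step two. Nothing is assumed about homogeneity, the principal part or the
loss of derivatives. Every such operator turns out to have a hypoelliptic
adjoint and a two-sided parametrix. On nilpotent groups of any step, we
characterise the operators having a parametrix with a singularity of polynomial
growth, and we show that the analogue of H\"ormander's condition implies
hypoellipticity. Two examples mark the limits of these results.
\end{abstract}

\maketitle

\section{Introduction}

The hypoelliptic operators with constant coefficients have been known since
H\"ormander's thesis \cite{H55}: $p(D)$ is hypoelliptic on $\bR^n$ if and only
if $\partial^\alpha p/p$ tends to $0$ at infinity for all $\alpha\neq0$. Its
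adjoint is then hypoelliptic too, and it has a parametrix in one of the
pseudo-differential classes of type $(\rho,\delta)$ of \cite{H67}. After the
work of Folland, Rothschild and Stein \cite{FS,RS}, it became natural to ask
for the corresponding theorem for left-invariant operators on a nilpotent Lie
group $G$.

For \emph{homogeneous} operators on graded groups, the answer was found by
Rockland \cite{Ro} on the Heisenberg group, and by Beals \cite{Be} and Helffer
and Nourrigat \cite{HN} in general. Such an operator $P$ is hypoelliptic exactly
when $\pi(P)$ is injective on smooth vectors for each non-trivial $\pi$ in the
unitary dual $\Gh$. This result has been extended in many directions, see e.g.\
\cite{Me83,CGGP} and, recently, \cite{AMY,Mo}. These extensions concern
operators with an injective principal symbol, which are the counterparts of the
elliptic and quasi-elliptic operators.

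However, there are many other hypoelliptic operators. Stein \cite{St} showed
that the Kohn Laplacian on functions of the Heisenberg group becomes
hypoelliptic once a non-zero constant is added; see also \cite{Me81}. Parenti
and Parmeggiani \cite{PP} studied this phenomenon for operators which are
transversally elliptic along a symplectic manifold. We know of no necessary and
sufficient condition covering all the left-invariant operators on any
non-abelian nilpotent group.

A language in which to state such a condition is provided by Fischer and
Ruzhansky \cite{FR,FRb}, following \cite{RT}. In their calculus, the symbol of
$P$ is the field of operators $\pi(P)$, and the derivatives in the Fourier
variable are replaced by \emph{difference operators} $\Delta^\alpha$. Their
classes $\Psi^m_{\rho,\delta}$ give sufficient conditions for hypoellipticity.
Here we ask whether symbols and differences decide hypoellipticity, and whether
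these classes contain all the parametrices, as they do on $\bR^n$.

Let $P$ be any scalar left-invariant differential operator on $G$. We measure
the size $\jb\pi$ of $\pi\in\Gh$ by the bottom of the spectrum of a Laplacian,
see \eqref{eq_size}. If $\pi(P)$ is invertible, the Leibniz rule defines
$\Delta^\alpha\pi(P)^{-1}$ by a finite formula within the single representation
$\pi$, see \eqref{eq_tau}. We obtain the following results.

\begin{description}
\item[(R1)] Let $G$ have step at most two. Then $P$ is hypoelliptic if and only
if there is $m$ such that, for each $\eps>0$ and all sufficiently large $\pi$,
the operator $\pi(P)$ is invertible and
$$
\|\Delta^\alpha\pi(P)^{-1}\|_{op}\le \jb\pi^m\eps^{|\alpha|}
\qquad\mbox{for}\ |\alpha|\le\log\jb\pi .
$$
In this case $P^*$ is hypoelliptic and $P$ has a two-sided parametrix.

\item[(R2)] Let $G$ have any step. Then $P$ has a two-sided parametrix with a
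singularity of polynomial growth if and only if $\pi(P)$ is invertible for large
$\pi$ and the order of $\Delta^\alpha\pi(P)^{-1}$ in $\jb\pi$ tends to $-\infty$
with $|\alpha|$. Moreover, the analogue \eqref{eq_horm} of H\"ormander's
condition implies hypoellipticity.

\item[(R3)] The logarithmic scale in (R1) is needed. On the Heisenberg group of
dimension five, there is a hypoelliptic operator of order six with no
parametrix in any class $\Psi^m_{\rho,\delta}$, $\rho>0$.

\item[(R4)] Result (R1) fails in step three, where there is a hypoelliptic
operator of order two whose adjoint is not hypoelliptic.
\end{description}

Thus the problem is settled in step two. In higher step we do not characterise
hypoellipticity itself, but (R2) covers the operators with a two-sided
parametrix in the classes of \cite{FR}, and it needs no gradation. Our conditions
are estimates, so these results do not supersede \cite{HN}, where the estimates
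are deduced from injectivity.

Several of our tools have antecedents. For homogeneous operators in step two,
Miller \cite{Mi} proved by an index computation that $P$ and $P^*$ are
hypoelliptic together, and Lemma \ref{lem_index} adapts this idea. Induction on
the centre is used in \cite{HN,Me83}, and Corwin \cite{Co} obtained solvability
from inverses in the representations. The logarithmic scale is familiar from
Ehrenpreis' work on convolution equations \cite{Eh}. The example in (R3) depends
on a Diophantine condition, as does local solvability in \cite{MR}.

Section \ref{sec_prel} fixes the notation and defines the differences of an
inverse. Result (R2) is proved in Section \ref{sec_any} and (R1) in Section
\ref{sec_two}. The examples (R3) and (R4) occupy Section \ref{sec_ex}.

\medskip

{\it Convention:} The value of the constant $C$ may change at each occurrence, but
it never depends on $\pi$. We write $\jb\xi=(1+|\xi|^2)^{1/2}$, and we always
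assume $P\ne0$.

\section{Preliminaries}\label{sec_prel}

Here we describe the operators, their parametrices and their symbols. We refer
to \cite{CG} for the representation theory of nilpotent groups.

\subsection{The group $G$}

Let $G$ be a connected, simply connected nilpotent Lie group. We fix a basis
$X_1,\ldots,X_n$ of its Lie algebra $\fg$ and integers
$1=\upsilon_1\le\ldots\le\upsilon_n$ such that the $X_j$ with $\upsilon_j\ge k$
span the $k$-th term of the lower central series. In particular $X_n$ is
central. We identify $G$ with $\bR^n$ by exponential coordinates, so that
$g^{-1}=-g$. We write $|g|$ for the Euclidean norm and
$[\alpha]=\sum\upsilon_j\alpha_j$. The Baker--Campbell--Hausdorff formula gives
\begin{equation}\label{eq_bch}
(gh)^\gamma=\sum_{\substack{[\alpha]+[\beta]\le[\gamma]\\ |\alpha|+|\beta|\ge|\gamma|}}
c^\gamma_{\alpha\beta}\,g^\alpha h^\beta ,
\end{equation}
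where $c^\gamma_{\alpha0}=c^\gamma_{0\alpha}$ is $1$ if $\alpha=\gamma$ and $0$
otherwise.

Let $\cE'$ be the convolution algebra of compactly supported distributions, with
unit $\delta_0$ and involution $K^*(g)=\overline{K(g^{-1})}$. We put
$\check K(g)=K(g^{-1})$, and $\wh K(\zeta)=\jb{K,e^{i\zeta\cdot g}}$ denotes the
\emph{Euclidean} Fourier transform. The operators
$T_Ku(g)=\int K(h)u(gh)\,dh$ are left-invariant and $T_KT_{K'}=T_{K*K'}$.

\subsection{Hypoellipticity and parametrices}

We identify a left-invariant differential operator $P$ with the distribution
$\phi\mapsto P\phi(0)$, and we denote its order by $\nu$. Then $P=T_P$, the formal
adjoint is $P^*$, and $(Pu)\check{\ }=P*\check u$. Hence $P$ is hypoelliptic if
and only if each distribution $u$ is smooth on any open set where $P*u$ is.

\begin{definition}
Let $F\in\cE'$ be smooth away from $0$. It is a \emph{left parametrix} of $P$ if
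$F*P-\delta_0$ is smooth, a \emph{right parametrix} if $P*F-\delta_0$ is smooth,
and a \emph{parametrix} if it is both. It is \emph{moderate} if for each $\alpha$
there is $k$ such that $|\partial^\alpha F(g)|\le C|g|^{-k}$ for $g\ne0$.
\end{definition}

By associativity, a left and a right parametrix differ by a smooth function. The
next lemma collects standard facts.

\begin{lemma}\label{lem_soft}
\begin{enumerate}
\item An operator with a left parametrix is hypoelliptic.
\item If $P$ is hypoelliptic and $P*E-\delta_0$ is smooth near $0$ for some
distribution $E$, then $P^*$ is hypoelliptic.
\item $P$ has a parametrix if and only if $P$ and $P^*$ are hypoelliptic.
\item If $P$ is hypoelliptic, $V$ is a ball centred at $0$ and $N\in\bN$, there is
$k$ with
\begin{equation}\label{eq_apriori}
\sum_{|\alpha|\le N}|\partial^\alpha u(0)|
\le C\big(\|Pu\|_{C^k(V)}+\sup_V|u|\big),\qquad u\in C^\infty(V).
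\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Convolution with a left parametrix does not increase singular supports, which
gives (1). In (2), $E$ is smooth in a punctured neighbourhood of $0$. Cutting it
off gives a right parametrix $F$ of $P$, and $F^*$ is a left parametrix of $P^*$.
If $P$ and $P^*$ are hypoelliptic, both have local fundamental solutions
\cite[Chapter 52]{Tr}, hence right parametrices, and (3) follows. Finally (4) is
the closed graph theorem for the inclusion in $C^\infty(V)$ of the Fr\'echet space
$\{u\in L^\infty(V):Pu\in C^\infty(V)\}$.
\end{proof}

\subsection{The unitary dual and the symbols}

Let $\pi\in\Gh$ act on $\cH_\pi$, with smooth vectors $\cH^\infty_\pi$. The
\emph{symbol} of $K\in\cE'$ is $\pi(K)=\int K(g)\pi(g)\,dg$, acting on
$\cH_\pi^\infty$. It satisfies $\pi(K*K')=\pi(K)\pi(K')$. We put
\begin{equation}\label{eq_size}
\cL=I-\sum_{j=1}^nX_j^2,\qquad
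\jb\pi^2=\inf\{(\pi(\cL)v,v):v\in\cH^\infty_\pi,\ \|v\|=1\}.
\end{equation}
A property holds \emph{for large $\pi$} if there is $R_0$ such that it holds for
every $\pi\in\Gh$ with $\jb\pi\ge R_0$. No set of Plancherel measure zero may be
neglected.

We have $\|\pi(\cL)v\|\ge\jb\pi^2\|v\|$ and, by \cite{Ne},
$\|\pi(X^\alpha)v\|\le C\|\pi(\cL)^{|\alpha|}v\|$. Therefore
\begin{align}
\|\pi(K)v\|&\le C\|\pi(\cL)^sv\|
&&\mbox{if $K\in\cE'$ has order at most $s$},\label{eq_order}\\
\|\pi(K)\|_{op}&\le\jb\pi^{-2N}\|\cL^N*K\|_{L^1}
&&\mbox{if $K\in C_c^{2N}(G)$}.\label{eq_decay}
\end{align}
For $s\in\bN_0$ and an operator $A$ on $\cH_\pi^\infty$, we denote by
$\|A\|_{-s}\in[0,\infty]$ the best constant in
$$
|(Av,v')|\le\|A\|_{-s}\,\|\pi(\cL)^sv\|\,\|\pi(\cL)^sv'\| .
$$
It is non-increasing in $s$ and equals $\|A\|_{op}$ for $s=0$. We call $\pi(P)$
\emph{invertible} when $\pi(P)$ and $\pi(P^*)$ are both bijections of
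$\cH_\pi^\infty$.

\begin{lemma}\label{lem_inj}
\begin{enumerate}
\item If $P$ is hypoelliptic, there is $k$ such that, for large $\pi$,
\begin{equation}\label{eq_inj}
\|v\|\le C\|\pi(\cL)^k\pi(P)v\|,\qquad v\in\cH_\pi^\infty .
\end{equation}
\item If $P$ has a parametrix, then $\pi(P)$ is invertible for large $\pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Applying \eqref{eq_apriori} to $u(g)=(\pi(g)v,v')$, we get
$\|\pi(\cL)v\|\le C(\|\pi(\cL)^k\pi(P)v\|+\|v\|)$, and the last term is absorbed
for large $\pi$. For (2), let $R\in C_c^\infty(G)$. Then $\pi(R)$ maps $\cH_\pi$
to $\cH_\pi^\infty$ and has norm at most $1/2$ for large $\pi$, so $I-\pi(R)$ is a
bijection of $\cH_\pi^\infty$. We apply this to the two remainders of the
parametrix and to their adjoints.
\end{proof}

\subsection{Difference operators}

We set $\Delta^\alpha\pi(K)=\pi(g^\alpha K)$. These are the difference operators
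of \cite{FR}, with the monomials as basis of the polynomials. On the families
$a=(a_\alpha)_{\alpha\in\bN_0^n}$ of linear maps of $\cH_\pi^\infty$, consider the
product
$$
(a\star b)_\gamma=\sum_{\alpha,\beta}c^\gamma_{\alpha\beta}\,a_\alpha b_\beta .
$$
It is associative because the group law is, and its unit is
$\mathbf 1=(I,0,0,\ldots)$. The Leibniz rule says that
$J(K)=(\Delta^\alpha\pi(K))_\alpha$ satisfies $J(K*K')=J(K)\star J(K')$.

Let $\sigma=J(P)$, and note that $\sigma_\beta=0$ for $|\beta|>\nu$. If $\pi(P)$ is
invertible, induction on $[\gamma]$ produces a left and a right inverse of
$\sigma$, hence an inverse $\tau$:
\begin{equation}\label{eq_tau}
\tau_0=\pi(P)^{-1},\qquad
\tau_\gamma=-\sum_{\alpha,\ \beta\ne0}c^\gamma_{\alpha\beta}\,
\tau_\alpha\sigma_\beta\tau_0\quad(\gamma\ne0).
\end{equation}
We \emph{define} $\Delta^\alpha\pi(P)^{-1}=\tau_\alpha$. The identity
$(gh)^{-1}=h^{-1}g^{-1}$ gives
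$c^\gamma_{\alpha\beta}=(-1)^{|\alpha+\beta+\gamma|}c^\gamma_{\beta\alpha}$. Hence
$\Delta^\alpha\pi(P^*)^{-1}$ is the formal adjoint of $(-1)^{|\alpha|}\tau_\alpha$.
If $F*P=\delta_0-R$, then $J(F)\star\sigma=\mathbf 1-J(R)$, and so
\begin{equation}\label{eq_tauF}
\tau=J(F)+J(R)\star\tau .
\end{equation}

For $\psi\in C^\infty(G)$, let $\psi_\alpha(h)$ be the coefficient of $g^\alpha$ in
the Taylor series of $g\mapsto\psi(gh)$ at $0$. Thus $\psi\mapsto\psi_\alpha$ is a
differential operator. Since $P$ is supported at $0$ and the group law is
associative, we have
\begin{equation}\label{eq_comm}
\psi\,(P*u)=\sum_\beta(g^\beta P)*(\psi_\beta u),\qquad
(\psi_\alpha)_\beta=\sum_\gamma c^\gamma_{\alpha\beta}\,\psi_\gamma .
\end{equation}

\section{Groups of any step}\label{sec_any}

In this section we prove the precise form of (R2).

\begin{theorem}\label{thm_any}
For a left-invariant differential operator $P$ on $G$, the following are
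equivalent.
\begin{enumerate}
\item[(i)] $P$ has a moderate parametrix.
\item[(ii)] There are $s\in\bN_0$, $R_0>0$ and numbers $m_\alpha$, with
$m_\alpha\to-\infty$ as $|\alpha|\to\infty$, such that for $\jb\pi\ge R_0$ the
operator $\pi(P)$ is invertible and
$$
\|\Delta^\alpha\pi(P)^{-1}\|_{-s}\le C_\alpha\jb\pi^{m_\alpha},
\qquad\alpha\in\bN_0^n .
$$
\end{enumerate}
\end{theorem}

Condition (ii) asks for no decay at the high frequencies within a given
$\cH_\pi$, and it says nothing about small $\pi$. We first show that such
information is not needed, provided that all cut-off functions are used.

\subsection{A criterion for smoothness}

We call $w\in\cE'$ \emph{rapid} if there is $s$ such that
$\sup_\pi\jb\pi^N\|\pi(w)\|_{-s}<\infty$ for all $N$. By \eqref{eq_order}, it
suffices to check this for large $\pi$.

\begin{proposition}\label{prop_smooth}
Let $w\in\cE'$. If $\psi w$ is rapid for every $\psi\in C^\infty(G)$, then $w$ is
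smooth.
\end{proposition}

\begin{proof}
We argue by induction on $n$, the case $n=0$ being trivial. Write $g=(g',t)$, where
$g'$ is the variable of $G'=G/\exp\bR X_n$, and let $(\xi,\mu)$ be the dual
variables. Let $w^0=\int w\,dt$. A representation $\pi\in\wh{G'}\subset\Gh$
satisfies $\pi(w)=\pi(w^0)$, and $\pi(\cL)$ is the same for the two groups. Also
$\phi\,(\psi w)^0=(\phi\psi w)^0$ for $\phi\in C^\infty(G')$. So $(\psi w)^0$
satisfies the hypothesis on $G'$, and it is smooth for every $\psi$. By the closed
graph theorem, $\psi\mapsto(\psi w)^0$ is continuous from $C^\infty(G)$ to
$C^\infty(G')$. Taking $\psi=e^{i\mu t}$, we find for each $N$ an integer $k_N$ with
\begin{equation}\label{eq_s1}
|\wh w(\xi,\mu)|\le C_N\jb\xi^{-N}\jb\mu^{k_N}.
\end{equation}

On the other hand, $\pi(X_n)$ is a scalar of modulus at most $\jb\pi$. As $w$ is
rapid, there is $s$ such that $K_j=\partial_t^jw$ satisfies
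$\sup_\pi\|\pi(K_j)\|_{-s}<\infty$ for every $j$. For $\phi\in C_c^\infty(G)$, the
Fourier inversion formula gives
$$
|\jb{K_j,\check\phi}|=\Big|\int_{\Gh}\tr\big(\pi(K_j)\pi(\phi)\big)d\pi\Big|
\le C_j\int_{\Gh}\tr|\pi(\cL^s*\phi*\cL^s)|\,d\pi ,
$$
where $d\pi$ is the Plancherel measure. The last integral is a continuous semi-norm
in $\phi$ which does not depend on $j$. So the orders of the $K_j$ are bounded by
some $k$, and
\begin{equation}\label{eq_s2}
|\wh w(\xi,\mu)|\le C_j\jb\xi^{k}\jb\mu^{k-j}.
\end{equation}
We multiply \eqref{eq_s1} by \eqref{eq_s2}, and choose first $N$ and then $j$
large. This shows that $\wh w$ decreases rapidly.
\end{proof}

\subsection{Proof of Theorem \ref{thm_any}}

Formally, \eqref{eq_comm} can be inverted as
$\pi(\psi u)\approx\sum_\alpha\tau_\alpha\pi(\psi_\alpha(P*u))$. The next lemma
controls the remainder in this expansion.

\begin{lemma}\label{lem_rem}
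Assume {\rm(ii)}. Let $u$ be a distribution and $\psi\in C_c^\infty(G)$. If
$\psi_\alpha(P*u)$ is smooth for all $\alpha$, then $\psi u$ is smooth.
\end{lemma}

\begin{proof}
The hypothesis is preserved when $\psi$ is multiplied by a smooth function. By
Proposition \ref{prop_smooth}, it suffices to show that $\psi u$ is rapid. For
$M\in\bN$ and large $\pi$, \eqref{eq_comm} gives
$$
\sum_{|\alpha|<M}\tau_\alpha\pi(\psi_\alpha(P*u))
=\sum_{|\gamma|<M+\nu}\Big(\sum_{|\alpha|<M,\ \beta}
c^\gamma_{\alpha\beta}\tau_\alpha\sigma_\beta\Big)\pi(\psi_\gamma u).
$$
Since $\tau\star\sigma=\mathbf 1$, we obtain the finite expansion
\begin{align*}
\pi(\psi u)={}&\sum_{|\alpha|<M}\tau_\alpha\pi(\psi_\alpha(P*u))\\
&+\sum_{|\gamma|<M+\nu}\ \sum_{|\alpha|\ge M,\ \beta}c^\gamma_{\alpha\beta}\,
\tau_\alpha\pi\big((g^\beta P)*(\psi_\gamma u)\big).
\end{align*}
Each term is estimated by
$$
|(\tau_\alpha\pi(K)v,v')|\le
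C\jb\pi^{m_\alpha}\|\pi(\cL^s*K)v\|\,\|\pi(\cL)^sv'\| .
$$
In the first sum $K$ is smooth, so these terms decay rapidly by \eqref{eq_decay}. In
the second, the order of $\cL^s*K$ is bounded by some $s'\ge s$ independent of $M$.
By \eqref{eq_order}, the norm $\|\cdot\|_{-s'}$ of each of these terms is at most
$C\jb\pi^{m_\alpha}$, with $|\alpha|\ge M$. As $M$ is arbitrary, $\psi u$ is rapid.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_any}]
Assume (ii). Lemma \ref{lem_rem} shows that $P$ is hypoelliptic. So is $P^*$, which
also satisfies (ii). Hence $P$ has a parametrix $F$. If $\psi\in C^\infty(G)$
vanishes to infinite order at $0$, so does each $\psi_\alpha$, and
$\psi_\alpha(P*F)$ is smooth. By Lemma \ref{lem_rem}, $\psi F$ is smooth. By the
closed graph theorem, $\psi\mapsto\psi F$ is continuous from this closed subspace of
$C^\infty(G)$ to $C^\infty(G)$. We take $\psi=\chi(\cdot/r)$, $0<r<1$, with
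$\chi\in C_c^\infty(G\setminus\{0\})$ equal to $1$ near the unit sphere. Then
$\|\psi F\|_{C^N}\le Cr^{-k_N}$, so $F$ is moderate.

Conversely, let $F$ be a moderate parametrix, with $F*P=\delta_0-R$. For large
$\pi$, the operator $\pi(P)$ is invertible and $\|\pi(R)\|_{op}\le1/2$. By
\eqref{eq_tauF}, $\eta=\tau-J(F)$ satisfies
$$
(I-\pi(R))\eta_\gamma=\pi(g^\gamma(R*F))
+\sum_{\alpha\ne0,\ \beta}c^\gamma_{\alpha\beta}\,\pi(g^\alpha R)\eta_\beta .
$$
By induction on $[\gamma]$, each $\|\eta_\gamma\|_{op}$ decays rapidly in $\jb\pi$.
Let $s$ be the order of $F$. Each $g^\alpha F$ has order at most $s$. For given $N$
and large $|\alpha|$, it agrees away from $0$ with a function in $C^{2N}_c(G)$.
It is equal to this function, because $\chi(g/r)g^\alpha F\to0$ as $r\to0$ when
$\chi\in C_c^\infty(G)$ and $|\alpha|>s$. Now (ii) follows from \eqref{eq_order} and
\eqref{eq_decay}.
\end{proof}

\subsection{H\"ormander's condition}

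The same method gives a sufficient condition in which no inverse appears.

\begin{corollary}
Let $P$ be non-constant and $\rho>0$. Assume that for large $\pi$,
\begin{equation}\label{eq_horm}
\|\Delta^\alpha\pi(P)v\|\le C\jb\pi^{-\rho}\|\pi(P)v\|,
\qquad\alpha\ne0,\ v\in\cH_\pi^\infty .
\end{equation}
Then $P$ is hypoelliptic.
\end{corollary}

\begin{proof}
Let $P*u$ be smooth in $\Omega$. For $\psi\in C_c^\infty(\Omega)$, put
$A(\psi)=\|\pi(P)\pi(\psi u)v\|$. By \eqref{eq_comm} and \eqref{eq_horm},
$$
A(\psi)\le C_N\jb\pi^{-N}\|v\|+C\jb\pi^{-\rho}\sum_{0<|\beta|\le\nu}A(\psi_\beta).
$$
We also have $A(\psi)\le C\|\pi(\cL)^sv\|$, with $s$ depending on $\psi$ only
through its support. Iteration gives $A(\psi)\le C_N\jb\pi^{-N}\|\pi(\cL)^sv\|$.
Some $g^\alpha P$ with $|\alpha|=\nu$ is a non-zero multiple of $\delta_0$, so
$\|\pi(\psi u)v\|\le CA(\psi)$ by \eqref{eq_horm}. Hence $\psi u$ is rapid, and
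Proposition \ref{prop_smooth} applies.
\end{proof}

\begin{remark}\label{rem_FR}
Let $G$ be graded, and let $P$ have a parametrix $F$. Suppose that $AP-I$ has a
smooth kernel for some $A\in\Psi^m_{\rho,\delta}$ with $\rho>0$. Computing $APT_F$
in two ways shows that $A-T_F$ has a smooth kernel. By \cite[Section 4.2]{FR}, the
convolution kernels of $A$ become $C^N$ after multiplication by any monomial of
high enough degree. So $F$ is moderate.
\end{remark}

\section{Groups of step two}\label{sec_two}

We now come to (R1), our main result.

\begin{theorem}\label{thm_two}
Let $G$ have step at most two, and let $P$ be a scalar left-invariant differential
operator on $G$. The following are equivalent.
\begin{enumerate}
\item[(a)] $P$ is hypoelliptic.
\item[(b)] $P^*$ is hypoelliptic.
\item[(c)] $P$ has a parametrix.
\item[(d)] There is $m\in\bN$ with the following property. For each $\eps>0$ there
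is $R_\eps$ such that, when $\jb\pi\ge R_\eps$, the operator $\pi(P)$ is invertible
and
$$
\|\Delta^\alpha\pi(P)^{-1}\|_{op}\le\jb\pi^m\eps^{|\alpha|}
\qquad\mbox{for}\ |\alpha|\le\log\jb\pi .
$$
\end{enumerate}
\end{theorem}

We will see that each of (a) and (d) forces an algebraic condition at the
characters of $G$. This condition takes care of the regularity in the non-central
variables, and it makes every $\pi(P)$ a Fredholm operator. It will then remain to
compute the index and to treat the central variables.

\subsection{The partial Fourier transform}

We write $g=(x,t)\in\bR^d\times\bR^{n-d}$, where $t$ is the variable of
$[\fg,\fg]$, so that
$$
(x,t)(x',t')=(x+x',\,t+t'+\tfrac12[x,x']).
$$
The product is affine in each factor. The dual variables are $(\xi,\mu)$, and
$K^\mu(x)=\int K(x,t)e^{i\mu\cdot t}dt$.

By the Stone--von Neumann theorem, each $\pi\in\Gh$ acts on some $L^2(\bR^l)$,
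$l\ge0$, with $\cH_\pi^\infty=\cS(\bR^l)$, and $\pi(K)$ is the operator with Weyl
symbol
$$
\bR^{2l}\ni z\longmapsto\wh K(\eta+M_\mu z,\mu).
$$
Here $\pi(0,t)=e^{i\mu\cdot t}$, so that $|\mu|\le\jb\pi$. The linear map $M_\mu$ is
injective, with norm at most $C|\mu|^{1/2}$, and $\eta$ is orthogonal to its range.
The Calder\'on--Vaillancourt theorem gives $c_0$ such that
\begin{equation}\label{eq_cv}
\|\pi(K)\|_{op}\le C\jb\mu^{c_0}\sup_{\xi,\ |\gamma|\le c_0}
|\partial_\xi^\gamma\wh K(\xi,\mu)| .
\end{equation}
For each $\mu$, a suitable multiple $d_\mu\pi$ of $d\eta$ satisfies
\begin{equation}\label{eq_hs}
\|K^\mu\|^2_{L^2(\bR^d)}=\int\|\pi(K)\|_{HS}^2\,d_\mu\pi .
\end{equation}

Let $\cJ$ be the space of $w\in\cE'$ such that for each $N$ there is $k\ge0$ with
\begin{equation}\label{eq_J}
|\wh w(\xi,\mu)|\le C\jb\xi^{-N}\jb\mu^k .
\end{equation}
Equivalently, $w^\mu$ is smooth and each $\|w^\mu\|_{C^N}$ grows at most
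polynomially in $\mu$. We shall use the following properties of $w\in\cJ$.
\begin{itemize}
\item If $\psi$ is smooth, $\psi w$ satisfies \eqref{eq_J} with the same $N$ and
$k$. The constant is controlled by a norm $\|\psi\|_{C^{k'}}$ near the support of
$w$.
\item The distributions $w^*$, $K*w$ and $w*K$ are in $\cJ$ for all $K\in\cE'$. This
follows from
$(K*w)^\mu(x)=\jb{K(y,t),e^{i\mu\cdot(t+[y,x]/2)}w^\mu(x-y)}$.
\item The Weyl symbol of $\pi(w)$ is Schwartz, so $\pi(w)$ maps $\cS'$ to $\cS$.
\item If also $|\wh w|\le C_N\jb\mu^{-N}$ for all $N$, then $w$ is smooth. To see
this, multiply this bound by \eqref{eq_J}.
\end{itemize}

\subsection{The condition at the characters}

Let $p$ be the polynomial $\wh P$. Consider the condition
\begin{equation}\label{eq_H}\tag{H}
p(\xi,0)\ne0\ \mbox{for large}\ \xi,\qquad
\lim_{\xi\to\infty}\frac{\partial^\alpha p(\xi,0)}{p(\xi,0)}=0
\quad\mbox{for all}\ \alpha\ne0 .
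\end{equation}
The derivatives are taken in $\mu$ as well as in $\xi$.

\begin{proposition}\label{prop_H}
Each of {\rm(a)} and {\rm(d)} implies \eqref{eq_H}.
\end{proposition}

Let $P_\xi=e^{-i\xi\cdot x}Pe^{i\xi\cdot x}$. It is the left-invariant operator with
$\wh{P_\xi}=p((\xi,0)+\cdot)$. For a power series $f=\sum f_\alpha g^\alpha$, put
$|f|_r=\sum|f_\alpha|r^{|\alpha|}$.

\begin{lemma}\label{lem_null}
If \eqref{eq_H} fails, there is $r_0>0$ with the following property. For each $N$,
there are a sequence $\xi\to\infty$ and power series $u_\xi$ such that
$$
u_\xi(0)=1,\qquad|u_\xi|_{r_0}\le C_N,\qquad|P_\xi u_\xi|_{r_0}\le C_N|\xi|^{-N}.
$$
\end{lemma}

\begin{proof}
Fix a Euclidean norm on the space of left-invariant operators of order at most
$\nu$. As \eqref{eq_H} fails, $P_\xi/\|P_\xi\|$ has a limit point $Q$ of order
$k\ge1$ as $\xi\to\infty$. So $(0,Q)$ lies in the closure of the semi-algebraic set
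$\{(\xi/|\xi|^2,P_\xi/\|P_\xi\|):\xi\neq0\}$. The analytic curve selection lemma
\cite[Proposition 8.1.13]{BCR} gives a curve $\xi(s)$, for small $s>0$, such that
$$
|\xi(s)|\asymp s^{-a}\ \mbox{with}\ a>0,\qquad
P_{\xi(s)}/\|P_{\xi(s)}\|=Q+\sum_{j\ge1}s^jQ_j .
$$
We claim that the equations
$$
Qu_0=0,\quad u_0(0)=1,\qquad
Qu_j=-\sum_{i=1}^jQ_iu_{j-i},\quad u_j(0)=0\quad(j\ge1),
$$
have solutions which are holomorphic in a neighbourhood of $0$ independent of $j$.
The lemma then follows with $u_{\xi(s)}=\sum_{j<M}s^ju_j$ and $M\ge a(N+\nu)$.

The claim is a form of the Cauchy--Kovalevskaya theorem, and we recall the argument.
After a linear change of variables and division by a constant,
$Q=\partial_1^k+\sum_{|\beta|\le k}a_\beta\partial^\beta$, where the $a_\beta$ are
polynomials and $a_{(k,0,\ldots,0)}(0)=0$. For $0<\theta<1$, let $\mathcal B_\theta$
be the Banach space of the series $\sum f_\gamma g^\gamma/\gamma!$ with finite norm
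$\sum|f_\gamma|\theta^{\gamma_1+|\gamma|}/|\gamma|!$. Its elements converge for
$\sum|g_i|<\theta^2$, and derivatives map it into $\mathcal B_{\theta'}$ for
$\theta'<\theta$. Let $S$ be the integration in $g_1$ from $0$. On
$\mathcal B_\theta$, multiplication by $g_i$ has norm at most $\theta$. So has
$\partial^\beta S^k$ if $|\beta|\le k$ and $\beta_1\ne k$. Hence $QS^k=I+O(\theta)$
is invertible for all $\theta$ below some $\theta_0$. We can therefore find
$u_0=1+S^kf_0$ and $u_j=S^kf_j$ successively, with $f_j\in\mathcal B_{\theta_j}$ and
$\theta_j$ strictly decreasing to $\theta_0/2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_H}]
Assume that \eqref{eq_H} fails. We apply \eqref{eq_apriori} to the first derivatives
of $u=e^{i\xi\cdot x}u_\xi$ on $V=\{|g|<r_0/2\}$. The left-hand side tends to
infinity, whereas the right-hand side is bounded if $N\ge k$ in Lemma
\ref{lem_null}. So (a) fails.

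Now assume (d) and consider the character $\pi=e^{i\xi\cdot x}$, for which
$\jb\pi=\jb\xi$. If $q$ is a polynomial, then $P_\xi q=\sum b_\alpha g^\alpha$ has
degree at most that of $q$. The identity $\tau\star\sigma=\mathbf 1$ reads
$q(0)=\sum\tau_\alpha b_\alpha$. We take for $q$ the part of $u_\xi$ of degree at most
$\log\jb\xi$, and we let $2\eps<r_0$. Then
$$
|P_\xi(u_\xi-q)|_\eps\le C\jb\xi^\nu|u_\xi-q|_{2\eps}
\le C\jb\xi^{\nu+\log(2\eps/r_0)} .
$$
For large $\xi$, we obtain
$$
1=q(0)\le\jb\xi^m|P_\xi q|_\eps
\le C\jb\xi^{m-N}+C\jb\xi^{m+\nu+\log(2\eps/r_0)} .
$$
This is absurd when $N>m$ and $\eps$ is small.
\end{proof}

Assume \eqref{eq_H}. By the Tarski--Seidenberg theorem, the supremum of
$|\partial^\alpha p(\xi,0)/p(\xi,0)|$ over $|\xi|=r$ is a semi-algebraic function of
$r$, so it decays like a power when $\alpha\ne0$. Hence there is $\rho\in(0,1/2]$
such that, for large $\xi$,
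\begin{equation}\label{eq_TS}
|\partial^\alpha p(\xi,0)|\le C|\xi|^{-2\rho|\alpha|}|p(\xi,0)| .
\end{equation}
Some derivative of $p$ is a non-zero constant, so $|p(\xi,0)|$ is bounded below for
large $\xi$.

\begin{lemma}\label{lem_B}
Assume \eqref{eq_H}. There is $B\in\cE'$, smooth away from $0$, such that
$B*P-\delta_0$ and $P*B-\delta_0$ are in $\cJ$. The function $\wh B$ is bounded and,
for fixed $\mu$ and large $\xi$,
\begin{equation}\label{eq_B}
|\partial_\xi^\gamma\wh B(\xi,\mu)|\le
C_{\gamma,\mu}|\xi|^{-\rho|\gamma|}|p(\xi,0)|^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
Expanding $e^{i\mu\cdot[x,x']/2}$, we find $\wh{K*P}=\wh K\#p$, where
\begin{equation}\label{eq_moyal}
a\#p=ap+\sum_{1\le|\beta|=|\gamma|\le\nu}c_{\beta\gamma}(\mu)\,
\partial_\xi^\beta a\,\partial_\xi^\gamma p
\end{equation}
and $c_{\beta\gamma}$ is a homogeneous polynomial of degree $|\beta|$. Let
$\Gamma=\{|\xi|>r,\ |\mu|<3|\xi|^\rho\}$, with $r$ large. By \eqref{eq_TS} and
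Taylor's formula in $\mu$, on $\Gamma$ we have $|p(\xi,\mu)|\asymp|p(\xi,0)|$ and
$|\partial^\alpha p|\le C|\xi|^{-2\rho|\alpha|}|p|$.

Let $S^k$ be the space of functions on $\Gamma$ with
$|\partial^\alpha a|\le C_\alpha|\xi|^{k-\rho|\alpha|}$ for all $\alpha$. The
differential operator $A:a\mapsto a-(a/p)\#p$ maps $S^k$ to $S^{k-2\rho}$. An
asymptotic sum $a\sim\sum_{j\geq0}A^j1$ in $S^0$ therefore satisfies
$(a/p)\#p-1\in\bigcap_kS^k$.

Choose $\chi\in S^0$, smooth on $\bR^n$ and supported in $\Gamma$, which equals $1$
where $|\xi|\ge2r$ and $|\mu|\le2|\xi|^\rho$. The function $b=\chi a/p$ satisfies
\eqref{eq_B}, and $|\partial^\alpha b(\zeta)|\le C\jb\zeta^{-\rho|\alpha|}$ on
$\bR^n$. So its inverse Fourier transform is Schwartz away from $0$. Cutting it off,
we get $B\in\cE'$ with $\wh B-b\in\cS$. Now $1-b\#p$ is bounded, and it decreases
rapidly on $\{|\mu|\le|\xi|^\rho\}$. Hence it is
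$O(\jb\xi^{-N}\jb\mu^{N/\rho})$ for all $N$, and $B*P-\delta_0\in\cJ$. The same
construction gives a right inverse of $P$ modulo the ideal $\cJ$, so $B$ is one as
well.
\end{proof}

\subsection{The index}

It is here that we use the fact that $P$ is scalar.

\begin{lemma}\label{lem_index}
If $P$ is hypoelliptic, then $\pi(P)$ is a bijection of $\cH_\pi^\infty$ for large
$\pi$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem_inj}, $\pi(P)$ is injective for large $\pi$, so we may assume
$l\ge1$. Let $B$ be given by Proposition \ref{prop_H} and Lemma \ref{lem_B}.

Let $\Sigma$ be the class of operators whose Weyl symbols satisfy
$|\partial^\gamma a(z)|\le C_\gamma\jb z^{-\rho-\rho|\gamma|}$. If $A\in\Sigma$, then
$A$ is compact on $L^2$, and $(I+A)v\in\cS$ implies $v\in\cS$; see
\cite[\S\S24--25]{Sh}. So $I+A$ is a Fredholm operator of index $0$ on $\cS$. This
applies to $\pi(B)\pi(P)$ and $\pi(P)\pi(B)$. Hence $\pi(P)$ and $\pi(B)$ are
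Fredholm on $\cS$, with opposite indices.

The map $\iota(x,t)=(x,-t)$ is an anti-automorphism of $G$. Let $P'=P\circ\iota$ as a
distribution, so that $\wh{P'}(\xi,\mu)=p(\xi,-\mu)$. For fixed $\mu$, \eqref{eq_TS}
gives
$$
|\partial_\xi^\gamma(p(\xi,-\mu)-p(\xi,\mu))|
\le C_\mu|\xi|^{-2\rho(1+|\gamma|)}|p(\xi,0)| .
$$
By \eqref{eq_B} and \eqref{eq_moyal}, $\pi(B*(P'-P))\in\Sigma$. So
$\pi(B)\pi(P')\in I+\Sigma$, and $\pi(P')$ is Fredholm with
$\ind\pi(P')=\ind\pi(P)$.

Let ${}^t\!A$ denote the transpose for the bilinear pairing of $L^2(\bR^l)$. Then
$\pi'(g)={}^t\pi(\iota g)$ is an irreducible unitary representation, and
$\jb{\pi'}=\jb\pi$ since $\cL\circ\iota=\cL$. We have ${}^t\pi(P')=\pi'(P)$. If
$v\in\cS'$ and $\pi'(P)v=0$, then $v=\pi'(\delta_0-B*P)v$ is in $\cS$, so $v=0$ by
Lemma \ref{lem_inj}. Hence the Fredholm operator $\pi(P')$ is onto, and
$\ind\pi(P)\ge0$. Being injective, $\pi(P)$ is onto.
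\end{proof}

\subsection{Proof of Theorem \ref{thm_two}}

We prove (a)$\Rightarrow$(b). By symmetry and Lemma \ref{lem_soft}, the conditions
(a), (b) and (c) are then equivalent. We finish with (c)$\Rightarrow$(d) and
(d)$\Rightarrow$(a).

\begin{proof}[Proof of {\rm(a)}$\Rightarrow${\rm(b)}]
Let $W=\delta_0-P*B\in\cJ$. Choose $R_0$ such that \eqref{eq_inj} and Lemma
\ref{lem_index} apply when $\jb\pi\ge R_0$. Write $W=W_0+W_1$, where
$W_0^\mu=1_{|\mu|\le R_0}W^\mu$. The function $W_0$ is smooth. Let
$\phi\in C_c^\infty(G)$ and $|\mu|>R_0$. By \eqref{eq_hs},
$$
(W^\mu,\phi^\mu)_{L^2}
=\int\tr\big(\pi(P^**\phi)^*\,\pi(P)^{-1}\pi(W)\big)\,d_\mu\pi .
$$
By \eqref{eq_inj}, $\|\pi(P)^{-1}\pi(W)\|_{HS}\le C\|\pi(\cL^k*W)\|_{HS}$. Therefore
$$
|(W^\mu,\phi^\mu)_{L^2}|\le C\|(\cL^k*W)^\mu\|_{L^2}\|(P^**\phi)^\mu\|_{L^2},
$$
and the first norm grows at most polynomially in $\mu$. Integrating in $\mu$, we get
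$|(W_1,\phi)|\le C\|P^**\phi\|_{H^s(\bR^n)}$ for some $s$. By the Hahn--Banach
theorem, there is a distribution $E$ with $P*E=W_1$. Then $P*(B+E)=\delta_0-W_0$, and
$P^*$ is hypoelliptic by Lemma \ref{lem_soft}.
\end{proof}

\begin{proof}[Proof of {\rm(c)}$\Rightarrow${\rm(d)}]
Let $F_0$ be a parametrix. Both $F_0$ and $B$ invert $P$ modulo $\cJ$, so
$F_0-B\in\cJ$ and $|\wh{F_0}|\le C\jb\mu^k$ for some $k$. By \eqref{eq_cv}, there is
$c$ such that
$$
\|\pi(\phi F_0)\|_{op}\le C\|\phi\|_{C^c}\jb\pi^c
$$
for all smooth $\phi$ supported in the unit ball.

Let $0<\eps<1$, and let $r<\eps/2$ be small. Let $F=\chi F_0$, where $\chi$ is
supported in $\{|g|<r\}$ and equals $1$ near $0$. Then $F*P=\delta_0-R$, with $R$
smooth and supported in the same ball. With constants depending on $r$ and $\eps$ but
not on $\alpha$, we have
$$
\|\pi(g^\alpha F)\|_{op}\le C\eps^{|\alpha|}\jb\pi^c,\qquad
\|\pi(g^\alpha R)\|_{op}\le C(2r)^{|\alpha|}\jb\pi^{-2}.
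$$
In step two, $c^\gamma_{\alpha\beta}\ne0$ implies $|\beta|\le|\gamma|$. Moreover, with
$C_G$ depending only on the group and $r$ small enough,
$$
\sum_{\alpha,\beta}|c^\gamma_{\alpha\beta}|(2r)^{|\alpha|}\eps^{|\beta|}
\le(2r+\eps+C_Gr\eps)^{|\gamma|}\le(2\eps)^{|\gamma|}.
$$

For large $\pi$, the operator $\pi(P)$ is invertible by Lemma \ref{lem_inj}. Fix a unit
vector $v\in\cH_\pi^\infty$, and let $M$ be the maximum of
$\eps^{-|\gamma|}\|\tau_\gamma v\|$ over $|\gamma|\le\log\jb\pi$. By \eqref{eq_tauF},
$$
M\le C\jb\pi^c+C\jb\pi^{-2}\,2^{\log\jb\pi}M .
$$
Hence $M\le\jb\pi^{c+1}$ for large $\pi$. As $c$ does not depend on $\eps$, this is
(d).
\end{proof}

\begin{proof}[Proof of {\rm(d)}$\Rightarrow${\rm(a)}]
The map $u\mapsto P*u$ commutes with right translations. So it suffices to show that
$u\in\cE'$ is smooth near $0$ if $P*u$ is. Proposition \ref{prop_H} and Lemma
\ref{lem_B} provide $B$, and
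$$
u=B*(P*u)+(\delta_0-B*P)*u .
$$
The first term is smooth near $0$ and the second is in $\cJ$. After a cut-off, we may
thus assume that $u\in\cJ$ and that $P*u$ is smooth in $\{|g|<2r\}$. If $G$ is abelian,
we are done. Otherwise, fix $\psi\in C_c^\infty(\{|g|<r/2\})$. It suffices to show that
\begin{equation}\label{eq_goal}
|\wh{\psi u}(\xi,\mu)|\le C_N\jb\mu^{1-N}\qquad\mbox{for all}\ N .
\end{equation}
We localise by means of the powers of the polynomial $q(g)=1-|g|^2/r^2$.

Let $0<\theta<1/8$. Choose $\phi\in C_c^\infty(\{q>-\theta\})$ equal to $1$ near
$\{q\ge0\}$, and put $w=\phi u$. Then $P*w=f_0+f_1$, where $f_0=\phi\,(P*u)$ is smooth.
The distribution $f_1$ is obtained from $u$ by a differential operator of order at most
$\nu$ whose coefficients are supported in $\{|q|<\theta\}$. As $u\in\cJ$, there is $k$
\emph{independent of $\theta$} such that
\begin{equation}\label{eq_f1}
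\|(\cL^m*(af_1))^\mu\|_{L^2}\le C_\theta\|a\|_{C^k(\{|q|<\theta\})}\jb\mu^k,
\qquad a\in C^\infty(G).
\end{equation}

Recall that $q(gh)^j=\sum_{|\alpha|\le2j}g^\alpha(q^j)_\alpha(h)$. We choose $\eps$ so
small that, for complex $g$ with $\max|g_i|\le2\eps$, we have $|q(gh)|\le2\theta$ for $h$
in a complex neighbourhood of $\{|q|\le\theta\}$, and $|q(gh)|\le2$ for $h$ in a complex
neighbourhood of $\{q\ge-\theta\}$. By Cauchy's estimates, for each $M$ and uniformly in
$j$ and $\alpha$,
\begin{equation}\label{eq_cauchy}
\|(q^j)_\alpha\|_{C^M(\{|q|<\theta\})}\le C\frac{(2\theta)^j}{(2\eps)^{|\alpha|}},\qquad
\|(q^j)_\alpha\|_{C^M(\{q>-\theta\})}\le C\frac{2^j}{(2\eps)^{|\alpha|}} .
\end{equation}

Let $\lambda$ be large, let $j$ be the integer part of $\frac14\log\lambda$, and let
$\lambda/2\le|\mu|\le2\lambda$. Every $\pi$ with this value of $\mu$ satisfies
$\jb\pi\ge R_\eps$ and $2j\le\log\jb\pi$. The identity $J(w)=\tau\star J(P*w)$ gives
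$$
\pi(q^jw)=\sum_{|\alpha|\le2j}\tau_\alpha\,\pi\big((q^j)_\alpha(f_0+f_1)\big).
$$
By (d), $\|\tau_\alpha\pi(K)\|_{HS}\le\eps^{|\alpha|}\|\pi(\cL^m*K)\|_{HS}$ for
$K\in\cJ$. Using \eqref{eq_hs}, \eqref{eq_f1}, \eqref{eq_cauchy} and the smoothness of
$f_0$, we obtain
$$
\|(q^jw)^\mu\|_{L^2}\le C_{\theta,N}\big((2\theta)^j\lambda^k+2^j\lambda^{-N-1}\big).
$$
Given $N$, we fix $\theta$ such that $k+\frac14\log(2\theta)\le-N$. Since $2^j\le\lambda$
and the supports are bounded, we get
$$
|\wh{q^jw}(\xi,\mu)|\le C\lambda^{-N}\qquad\mbox{for}\ \lambda/2\le|\mu|\le2\lambda .
$$
For arbitrary $\mu$ we have $|\wh{q^jw}|\le C\lambda\jb\mu^{k'}$ for some $k'$, since
$w\in\cJ$.

Finally, $\psi u=(\psi q^{-j})(q^jw)$. As $q\ge3/4$ on the support of $\psi$, we have
$\|\psi q^{-j}\|_{C^M}\le C_M2^j$, and so
$|\wh{\psi q^{-j}}(\zeta)|\le C_M\lambda\jb\zeta^{-M}$ for all $M$. We evaluate the
convolution of these two Fourier transforms at a point $(\xi,\mu)$ with $|\mu|=\lambda$.
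The points $(\xi',\mu')$ with $|\mu'-\mu|\le\lambda/2$ contribute $O(\lambda^{1-N})$, and
the others contribute less than any power of $\lambda$. This proves \eqref{eq_goal}.
\end{proof}

\begin{corollary}
Let $G$ have step at most two.
\begin{enumerate}
\item A hypoelliptic left-invariant operator $P$ has a local fundamental solution. There is
also $k$ such that $Pu\in H^s_{loc}(\Omega)$ implies $u\in H^{s-k}_{loc}(\Omega)$, for all
$s\in\bR$ and all open sets $\Omega$.
\item A product $PQ$ of left-invariant operators is hypoelliptic if and only if both factors
are.
\end{enumerate}
\end{corollary}

\begin{proof}
The first point follows from (b) and (c), since a parametrix has finite order. If $PQ$ is
hypoelliptic, so is $Q$. By the theorem $Q^*P^*$ is hypoelliptic, hence $P^*$, hence $P$. The
converse is clear.
\end{proof}

\begin{remark}
Theorem \ref{thm_two} does not hold for square systems. On the Heisenberg group of dimension
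five, $\bar\partial_b+\bar\partial_b^*$ is a hypoelliptic $2\times2$ system on $(0,1)$-forms
\cite{FS}, whereas its adjoint annihilates all the CR functions.
\end{remark}

\section{Two examples}\label{sec_ex}

In this section we prove (R3) and (R4).

\subsection{A parametrix outside the calculus}

Let $G$ be the Heisenberg group with coordinates $(x_1,y_1,x_2,y_2,t)$ and vector fields
$X_j=\partial_{x_j}-\frac12y_j\partial_t$, $Y_j=\partial_{y_j}+\frac12x_j\partial_t$ and
$T=\partial_t$. Put $L_j=-X_j^2-Y_j^2$ and $L=L_1+L_2$. For $\beta>0$, let
$$
P_\beta=L^3+iL^2(L_1-\beta L_2)-T^4 .
$$
In this subsection $k=(k_1,k_2)$ runs over the pairs of odd positive integers, and
$$
|k|=k_1+k_2,\qquad z_k=|k|^3+i|k|^2(k_1-\beta k_2),\qquad h_k=|\operatorname{Im}z_k| .
$$
The joint spectral measure of $(L_1,L_2,-iT)$ is carried by the rays
$\{(k_1|\lambda|,k_2|\lambda|,\lambda):\lambda\ne0\}$. On these rays, $P_\beta$ is the
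multiplier $|\lambda|^3(z_k-|\lambda|)$.

\begin{proposition}
\begin{enumerate}
\item $P_\beta$ is hypoelliptic if and only if $h_k/\log|k|\to\infty$ as $|k|\to\infty$.
\item If $P_\beta$ has a moderate parametrix, then $1+h_k\ge c|k|^c$ for some $c>0$.
\item For some $\beta$, the operator $P_\beta$ is hypoelliptic and has no moderate parametrix.
It then has no left parametrix in any class $\Psi^m_{\rho,\delta}$ with $\rho>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Null solutions.} The Laguerre functions $\ell_a$ are given by
$$
\sum_{a\ge0}\ell_a(y)\omega^a
=(1-\omega)^{-1}\exp\Big(-\frac y2\,\frac{1+\omega}{1-\omega}\Big).
$$
For $\lambda>0$, the function
$e^{i\lambda t}\prod_j\ell_{(k_j-1)/2}(\lambda(x_j^2+y_j^2)/2)$ is an eigenfunction of $L_j$
with eigenvalue $k_j\lambda$. By analyticity this is true for complex $\lambda$. Taking
$\lambda=z_k$, we get $u_k$ with $P_\beta u_k=0$ and $T^Nu_k(0)=(iz_k)^N$.

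Suppose $h_k\le|k|^2$, so that $\tan|\arg z_k|\le1/|k|$. On the circle $|\omega|=1-1/|k|$, we
have $\tan|\arg\frac{1+\omega}{1-\omega}|\le|k|$. So the exponential above has modulus at most
$1$ when $y\in z_k\bR_+$, and Cauchy's estimate gives
$$
|u_k|\le4|k|^2e^{h_k|t|}.
$$
If $h_k\le C\log|k|$ along a sequence, this contradicts \eqref{eq_apriori} for large $N$. Hence
the condition in (1) is necessary.

Let $F$ be a moderate parametrix, and let $\chi$ be supported in the unit ball and equal to $1$
near $0$. The function $R_r=\delta_0-(\chi(\cdot/r)F)*P_\beta$ is supported in $\{|g|\le r\}$,
and $\|R_r\|_{C^1}\le Cr^{-M}$ for some $M$ and all $r\le1$. We have $u_k=T_{R_r}u_k$. With
$r=(1+h_k)^{-1}$, this gives
$$
|k|^3\le|Tu_k(0)|\le C(1+h_k)^M|k|^2
$$
whenever $h_k\le|k|^2$, and (2) follows.

\emph{Sufficiency in {\rm(1)}.} Let $A(\eta_1,\eta_2,\lambda)$ be bounded and even in $\eta_1$
and in $\eta_2$. Call it \emph{local} if its inverse Fourier transform on $\bR^3$ is Schwartz
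away from $0$. Then $A(\sqrt{L_1},\sqrt{L_2},-iT)$ has a kernel which is smooth away from $0$.
Indeed, we can write $A=A_1+A_2$, where $A_2$ is Schwartz and $A_1$ is the Fourier transform of
a distribution with arbitrarily small support, with the same parity as $A$. The kernel for $A_2$
is smooth since $\cL=I+L-T^2$ is elliptic. The operator for $A_1$ is a superposition of the
$\cos(s_1\sqrt{L_1})\cos(s_2\sqrt{L_2})e^{s_3T}$ with $s$ small. Its kernel has small support by
finite propagation speed \cite{Mr}.

Let $f$ be the polynomial such that $P_\beta=f(\sqrt{L_1},\sqrt{L_2},-iT)$, so that
$\operatorname{Re}f=|\eta|^6-\lambda^4$. Take $\psi\in C_c^\infty(1/2,2)$ equal to $1$ near $1$.
The function $(1-\psi(\lambda^4/|\eta|^6))/f$ is smooth away from $0$ and quasi-homogeneous of
negative degree. Multiplied by a radial smooth function which is $0$ near $0$ and $1$ near
infinity, it gives a local function $A'$.

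Assume $h_k/\log|k|\to\infty$. Take $\chi\in C_c^\infty(-1,1)$ with $\chi(0)=1$, and put
$$
a_k=|\lambda|^{-3}\psi\Big(\frac{|\lambda|}{|k|^3}\Big)
\prod_{j=1,2}\chi\Big(\frac{\eta_j^2}{|\lambda|}-k_j\Big),\qquad
A''=\sum_{k:\,h_k\ge1}\frac{a_k}{z_k-|\lambda|}.
$$
The $a_k$ have disjoint supports, on which $|\lambda|\asymp|k|^3$ and $|\eta|\le C|k|^2$. Hence
$|\partial^\gamma a_k|\le C_\gamma|k|^{-|\gamma|}$. Let $b_k^\pm$ be the inverse Fourier transform
of $1_{\pm\lambda>0}a_k$. For all $\gamma$ and $N$, we get
$$
|\partial^\gamma b_k^\pm(s)|\le C_{\gamma,N}|k|^{9+3|\gamma|}(1+|k||s|)^{-N}.
$$
Division by $z_k\mp\lambda$ amounts to a convolution in $s_3$ with a function bounded by
$e^{-h_k|s_3|}$. So the derivative $\partial^\gamma$ of the inverse Fourier transform of the
$k$-th term of $A''$ is bounded by
$$
C_{\gamma,N}|k|^{9+3|\gamma|}\big((1+|k||s|)^{-N}+e^{-h_k|s|/2}\big).
$$
The sum over $k$ converges away from $0$ and decays rapidly, so $A''$ is local. On the $k$-th ray
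we have $\lambda^4/|\eta|^6=|\lambda|/|k|^3$. Hence the restriction of $(A'+A'')f-1$ to the rays is
bounded, with bounded support, and the corresponding kernel is smooth. Cutting off the kernel of
$A'+A''$, we obtain a left parametrix of $P_\beta$.

\emph{Proof of {\rm(3)}.} We define $\beta$ by its continued fraction $[1;d_1,d_2,\ldots]$, with
convergents $p_j/q_j$, by taking for $d_{j+1}$ the least odd integer greater than
$q_j/\log^2(2q_j)$. Then $q_j^2|p_j-\beta q_j|\asymp\log^2(2q_j)$. If $k_1/k_2$ is not a
convergent, Legendre's theorem gives $h_k\ge|k|/2$. If $k=b(p_j,q_j)$ with $b\in\bN$, then
$h_k\asymp b^3\log^2(2q_j)$. Hence $h_k\ge c\log^2|k|$ for all $k$, and $P_\beta$ is hypoelliptic.

Since the $d_j$ are odd, $p_j$ and $q_j$ are both odd when $j$ is a multiple of $3$. For these
pairs $k$ we have $h_k\le C\log^2|k|$. By (2), the parametrix given by Theorem \ref{thm_two} is not
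moderate, and Remark \ref{rem_FR} concludes the proof.
\end{proof}

\subsection{A group of step three}

Let $\fg$ have the basis $X,Y,Z,W,T$, with non-zero brackets
$$
[X,Y]=Z,\qquad[X,Z]=[Y,W]=T .
$$
It has step three, and it is graded with weights $1,1,2,2,3$. We denote the dilations by $D_r$.
They are automorphisms for all real $r\ne0$.

\begin{proposition}
The homogeneous operator $P=W-X^2-Y^2+6iZ$ is hypoelliptic. It satisfies none of the conditions
{\rm(b)}, {\rm(c)} and {\rm(d)} of Theorem \ref{thm_two}, and it has no local fundamental solution.
\end{proposition}

\begin{proof}
The representations which vanish on $T$ are those of the product of the three-dimensional Heisenberg
group and $\bR$. In the non-trivial ones, $P$ is either the scalar $i\omega+|\xi|^2$ with
$(\xi,\omega)\ne0$, or diagonal with eigenvalues $i\omega+k|\zeta|-6\zeta$, where $k$ is odd and
$\zeta\ne0$. So it is injective.

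The other coadjoint orbits are the hyperplanes on which $T$ takes a non-zero constant value. They
correspond to the $\pi\circ D_r$, $r\ne0$, where $\pi$ acts on $L^2(\bR^2_{x,s})$ by
$$
X\mapsto\partial_x,\quad Y\mapsto i(x^2/2-s),\quad Z\mapsto ix,\quad
W\mapsto\partial_s,\quad T\mapsto i .
$$
Here $\cH_\pi^\infty=\cS(\bR^2)$ and
$$
\pi(P)=\partial_s-\partial_x^2+V,\qquad V=(x^2/2-s)^2-6x .
$$
We claim that $\pi(P)$ is injective but not onto. Then $P$ is hypoelliptic by the theorem of Helffer
and Nourrigat recalled in the Introduction. Since $\jb{\pi\circ D_r}\ge|r|^3$, condition (d) fails,
and the other assertions follow from Lemmata \ref{lem_soft} and \ref{lem_inj}.

Let $v\in\cS$ be real, with $\pi(P)v=f\ge0$. Its negative part $v_-$ satisfies
$$
\frac d{ds}\int v_-^2\,dx\le-2\int Vv_-^2\,dx .
$$
We have $V\ge0$ for $s\le-3$, and $V$ is bounded below when $s$ is bounded. So $v_-=0$ for $s\le-3$,
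and then everywhere by Gronwall's lemma. Thus $v\ge0$. As $\pi(P)$ has real coefficients, this implies
that it is injective.

For large $s$, put $r=\sqrt{2s}$, $y=\sqrt r(x-r)$, $\omega=1-y^2$ and $\phi=(\omega_+)^2$. The
function $\phi$ is of class $C^{1,1}$. For $|y|<1$, we have $V=r(y^2-6)+o(1)$ and
$\partial_s\phi=o(1)$ as $s\to\infty$, and $\partial_x^2\phi=r(8-12\omega)$. Hence
$$
\partial_s\phi+\partial_x^2\phi-V\phi=r(8-12\omega+5\omega^2+\omega^3)+o(1)\ge r+o(1)
$$
there. So the left-hand side is non-negative almost everywhere for $s$ greater than some $s_1$. Choose
$f\ge0$ in $C_c^\infty(\{s>s_1\})$ with $\iint f\phi>0$. If $\pi(P)v=f$ had a solution in $\cS$, its
real part would be a non-negative solution $v$, and
$$
\frac d{ds}\int v\phi\,dx\ge\int f\phi\,dx\qquad\mbox{for}\ s>s_1 .
$$
Then $\int v\phi\,dx\ge\iint f\phi>0$ for all large $s$, which is impossible for $v\in\cS$.
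\end{proof}

\end{document}
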